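\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[bookmarks=false]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\som}{\mathfrak{so}_m}
\newcommand{\om}{\mathfrak{o}_m}
\newcommand{\Web}{\mathbf{Web}}
\newcommand{\SWeb}{\mathbf{SWeb}}
\newcommand{\Fund}{\mathbf{Fund}}
\newcommand{\Rep}{\mathbf{Rep}}
\newcommand{\one}{\mathbf 1}
\newcommand{\spl}{\mathsf s}
\newcommand{\mrg}{\mathsf m}
\newcommand{\cu}{{\cup}}
\newcommand{\ca}{{\cap}}
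\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\epsilon}
\newcommand{\beps}{\boldsymbol\epsilon}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\web}[1]{\begin{tikzpicture}[scale=.42,very thick,
 baseline={([yshift=-.6ex]current bounding box.center)},
 every node/.style={font=\scriptsize,black}]#1\end{tikzpicture}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rot}{rot}

\title{Integral webs for the quantum spin and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We present the monoidal category generated by the spin representations of quantum $\som$, for all $m\ge3$ and over every commutative $\Z[q^{\pm1}]$-algebra. Its morphism spaces have bases indexed by plane partitions. When the quantum dimension of a (half-)spin representation is invertible, we deduce a trivalent presentation which includes the exterior powers. This solves Kuperberg's problem in type $D$, and describes all tilting modules in types $B$ and $D$ exactly when the exterior powers are tilting.
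\end{abstract}

\maketitle

\section{Introduction}

Kuperberg \cite{Kup} asked for a presentation, by planar graphs and local relations, of the category generated by the fundamental representations of a quantum group. He found one in rank two, and types $A$ and $C$ were settled in \cite{CKM} and \cite{BERT}. For the orthogonal group, Bodish and Wu \cite{BW} presented the category generated by the exterior powers, over $\mathbb C(q)$ and over $\mathbb C$ at $q=1$.

Two later papers go further. Bodish and Tubbenhauer \cite{BT} treat $O(m)$ at $q=1$ in characteristic different from two. Bodish, Elias and Rose \cite{BER2} add the spin representation for odd $m$, which settles type $B$ over $\mathbb C(q)$; they leave the integral presentation open. For generic $q$ there is also Wenzl's description of the centralizers of tensor powers of the spin representation \cite{Wen1,Wen2}, and a full diagrammatic functor due to McNamara and Savage \cite{MS}.

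To our knowledge, Kuperberg's problem has remained open in type $D$, and no presentation valid at roots of unity was known for general $m$. This paper addresses both questions.

\subsection{Results}

\begin{notation}
Let $\A=\Z[q^{\pm1}]$ and $\F=\mathbb Q(q)$, and let $R$ be a commutative $\A$-algebra. Fix $m\ge3$, with $m=2n+1$ (type $B$) or $m=2n$ (type $D$). Put $t=-q^2$. Put $g=-q$ in type $B$ and $g=1$ in type $D$. All quantum integers and binomials are taken in $t$, so $[k]=(t^k-t^{-k})/(t-t^{-1})$. For $k\in\Z$ and $a\ge0$, set
\[
c_k=\frac{gt^k-g^{-1}t^{-k}}{t-t^{-1}},\qquad \delta_k=gt^k+g^{-1}t^{-k},\qquad
Y_a(x)=\frac1{[a]!}\prod_{s=0}^{a-1}(x-c_{1-a+2s}).
\]
Let $Z_0=1$ and $Z_a=xY_{a-1}/[a]$ for $a>0$. Finally, let $d=\delta_0\cdots\delta_{n-1}$ in type $B$ and $d=\delta_1\cdots\delta_{n-1}$ in type $D$. Up to sign, $d$ is the quantum dimension of a (half-)spin representation:
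\[
\prod_{i=1}^n(q^{2i-1}+q^{1-2i})\quad\text{in type $B$},\qquad \prod_{i=1}^{n-1}(q^{2i}+q^{-2i})\quad\text{in type $D$}.
\]
\end{notation}

Spin strands carry \emph{colours}. In type $D$ there are two colours $\pm$. In type $B$ there is one colour $\eps$, and we agree that $-\eps=\eps$. Write $\eps^*=(-1)^n\eps$. We will have cups $\cu:\one\to\eps\otimes\eps^*$, caps $\ca:\eps\otimes\eps^*\to\one$, and \emph{boxes}
\[
X^{(a)}:\eps\otimes\eta\longrightarrow(-1)^a\eps\otimes(-1)^a\eta .
\]
Such a box has \emph{kind $Y$} if $\eta=(-1)^{a-1}\eps$, and \emph{kind $Z$} otherwise. Its polynomial $\chi^{(a)}=\chi^{(a)}_{\eps\eta}$ is $Y_a$ or $Z_a$ accordingly. We put $\bar a=n-1-a$ for a box of kind $Y$ in type $D$, and $\bar a=n-a$ in all other cases. Rotation by a quarter turn is
\[
\rot f=(1\otimes1\otimes\ca)(1\otimes f\otimes1)(\cu\otimes1\otimes1).
\]
A relation written without colours is imposed for every colouring. Call $(i,j,k)$ \emph{admissible} if $i+j+k$ is even and at most $2m$, and each entry is at most the sum of the other two.

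\begin{defn}\label{D:web}
Suppose $d\in R^\times$. The strict $R$-linear monoidal category $\Web_R(\som)$ has as generating objects the colours and the labels $1,\dots,n$. In type $D$ the label $n$ is replaced by two labels $n^\pm$. The label $0$ denotes the unit object. The generating morphisms are
\[
\spl_j^\eps=\web{\draw[gray](-.8,1.8)node[above]{$\eps$}--(0,1)--(.8,1.8);\draw(0,1)--(0,0)node[below]{$j$};}:j\to\eps\otimes(-1)^{n-j}\eps,\qquad
\mrg_j^\eps=\web{\draw[gray](-.8,0)node[below]{$\eps$}--(0,.8)--(.8,0);\draw(0,.8)--(0,1.8)node[above]{$j$};}:\eps\otimes(-1)^{n-j}\eps\to j
\]
for $0\le j\le n$, where $j=n$ means $n^\eps$ in type $D$. Put $\cu=\spl_0$, $\ca=d\,\mrg_0$, and
\begin{gather}
X^{(a)}=\sum_j\chi^{(a)}_{\eps\eta}(c_{n-j})\;\spl_j^{(-1)^a\eps}\,\mrg_j^\eps\quad\text{on }\eps\otimes\eta,\label{E:Xweb}\\
T_{ij}^k=\web{\draw[gray](-1,0)--(1,0)--(0,1.5)--cycle;\draw(-1,0)--(-1.5,-.8)node[below]{$i$};\draw(1,0)--(1.5,-.8)node[below]{$j$};\draw(0,1.5)--(0,2.4)node[above]{$k$};}=\mrg_k(1\otimes\ca\otimes1)(\spl_i\otimes\spl_j).\notag
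\end{gather}
The sum runs over the $j$ with $\eta=(-1)^{n-j}\eps$, omitting terms with zero coefficient. The relations are as follows.
\begin{enumerate}
\item[(W1)] $(\ca\otimes1)(1\otimes\cu)=1=(1\otimes\ca)(\cu\otimes1)$.
\item[(W2)] $\mrg_j\spl_j=1$, $\ \mrg_i\spl_j=0$ for $i\ne j$, and $\sum_j\spl^\eps_j\mrg^\eps_j=1$ on $\eps\otimes\eta$.
\item[(W3)] $\rot X^{(a)}=X^{(\bar a)}$ whenever $a,\bar a\ge0$.
\item[(W4)] If $i+j+k<m$, then $T_{ij}^k=0$ when $(i,j,k)$ is not admissible, and $T_{ij}^k$ is independent of its colouring when $(i,j,k)$ is admissible.
\end{enumerate}
\end{defn}

The coefficients in \eqref{E:Xweb} lie in $\A$, by Lemma \ref{L:integral}. Let $\Rep_R$ be the category of type $\one$ weight modules for Lusztig's form of quantum $\som$ over $R$. Let $\Fund_R(\som)$ be the full monoidal subcategory generated by the spin modules $S^\eps$ and the exterior powers $\Lambda^j$, $1\le j\le n$, where $\Lambda^n$ is split into $\Lambda^{n^\pm}$ in type $D$. These modules are constructed in Section \ref{SS:ext}. They include all fundamental representations.

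\begin{thm}\label{T:main}
If $d\in R^\times$, there is an equivalence of $R$-linear monoidal categories
\[
\Phi_R:\Web_R(\som)\longrightarrow\Fund_R(\som),\qquad \eps\mapsto S^\eps,\quad j\mapsto\Lambda^j .
\]
\end{thm}

We deduce this from a theorem with no hypothesis on $R$. It concerns the category $\SWeb_R(\som)$ of Definition \ref{D:sweb}, generated by cups, caps and boxes, with relations on at most three strands.

\begin{thm}\label{T:spin}
For every commutative $\A$-algebra $R$, there is a fully faithful monoidal functor $\Phi_R:\SWeb_R(\som)\to\Rep_R$ with $\eps\mapsto S^\eps$. Put $S=\bigoplus_\eps S^\eps$. The images of the webs $w(\pi,\beps)$ of Definition \ref{D:basis}, which are indexed by coloured plane partitions of staircase shape, form an $R$-basis of $\Hom(\one,S^{\otimes2r})$.
\end{thm}

\begin{cor}\label{C:tilt}
Let $R$ be a field of any characteristic, with any $q\in R^\times$.
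\begin{enumerate}
\item[(a)] If $d\ne0$, the generators of $\Fund_R(\som)$ are Weyl modules, and the additive Karoubi envelope of $\Web_R(\som)$ is equivalent to the category of all tilting modules.
\item[(b)] If $d=0$, the Weyl module corresponding to some exterior power is not tilting.
\item[(c)] In either case, the additive Karoubi envelope of $\SWeb_R(\som)$ is equivalent to the category of direct sums of trivial modules and summands of modules $S\otimes T$, with $T$ tilting.
\end{enumerate}
\end{cor}

Thus the condition on $d$ in part (a) is sharp. We now return to the orthogonal group. For odd $m$ it is $SO(m)\times\Z/2$, and the category of \cite{BW} is recovered from Theorem \ref{T:main}: identify $\Lambda^j$ with $\Lambda^{m-j}$ for $0\le j\le m$, and keep only morphisms whose boundary labels have even sum. For even $m$ there is a colourless presentation.

\begin{thm}\label{T:orth}
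Let $m=2n$ and $2d\in R^\times$. Let $\Web_R(\om)$ be generated by objects $S,1,\dots,m$ and morphisms $\spl_j:j\to S\otimes S$ and $\mrg_j:S\otimes S\to j$ for $0\le j\le m$. Put $\cu=\spl_0$, $\ca=2d\,\mrg_0$, and
\[
Y^{(a)}=\sum_{n-j\,\equiv\, a-1\ (2)}Y_a(c_{n-j})\,\spl_j\mrg_j,\qquad Z^{(a)}=\sum_{n-j\,\equiv\, a\ (2)}Z_a(c_{n-j})\,\spl_j\mrg_j .
\]
Impose \textup{(W1)}, \textup{(W2)}, the relations $\rot Y^{(a)}=Y^{(n-1-a)}$ for $0\le a<n$ and $\rot Z^{(a)}=Z^{(n-a)}$ for $0\le a\le n$, and $T_{ij}^k=0$ for $(i,j,k)$ not admissible. Then $\Web_R(\om)$ is equivalent to the full monoidal category of $U_R(\om)$-modules generated by $S,\Lambda^1,\dots,\Lambda^m$.
\end{thm}

For $R=\mathbb C(q)$, and for $R=\mathbb C$ with $q=1$, the full subcategory on the labels $1,\dots,m$ is the category presented in \cite{BW}.

\subsection{Idea of the proof}

The algebra $\End(S\otimes S)$ is generated over $\F$ by the colour projections and one operator $C$. On three strands, $C$ acting on one pair is tridiagonal in an eigenbasis of $C$ acting on the other pair. The integral consequences of this fact let us push a box with a large label below an adjacent box with a smaller label. They also imply that the two shapes of triangle have the same span. These two moves reduce any web to a staircase of boxes whose labels form a plane partition. We then evaluate the staircases and find that their leading terms are exactly the dominant lattice paths. This proves fullness and faithfulness at once, over any ring. When $d$ is invertible, the boxes can be diagonalized, and the relations on three strands become (W4).

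Several ingredients come from earlier work. The operator $C$ and its cubic relation are Wenzl's \cite{Wen1,Wen2}. In type $B$ the boxes are the elements $\mathsf X^{(a)}$ of Bodish--Elias--Rose \cite{BER1}; see also their discussion of web bases in \cite[\S1.2]{BER2}. In type $D$ they are $\iota$divided powers \cite{BaW,BeW}, and our relations on three strands are akin to the Serre--Lusztig relations of \cite{CLW}. Indexing webs by dominant paths and comparing leading terms is the strategy of \cite{Kup,Wes,Eli}. Our proofs do not use the presentations in \cite{BW,BT,BER2}.

\subsection{Future work}

Three things are not achieved here. First, when $d=0$, Corollary \ref{C:tilt}(c) may miss some tilting modules, and by part (b) the exterior powers cannot all serve as the missing generators. Second, the coefficients of the triangle relations in $\SWeb$ are computed by polynomial division. We have no closed formula for them, and have not compared them with \cite[Conjecture 1.19]{BER2}. Third, Theorem \ref{T:orth} uses spin strands. We do not give an integral presentation by exterior powers alone.

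\subsection{Structure of the paper}

Section 2 defines $\SWeb$ and finds a spanning set. Section 3 constructs the intertwiners, and Section 4 checks the relations. Section 5 proves the results stated above.

\section{The spin web category}

\subsection{Definition}

A subscript $i$ on a box means that it acts on strands $i$ and $i+1$. For $\{i,j\}=\{1,2\}$ and $a,b,c\ge0$, a \emph{triple} is a formal word $X_i^{(a)}X_j^{(b)}X_i^{(c)}$ with a coloured source. Its \emph{symbol} is
\[
\chi^{(a)}(x)\,\chi^{(b)}(y)\,\chi^{(c)}(z)\in\F[x,y,z],
\]
where each box contributes its own polynomial. Let $\Sigma_b(x,z)$ be the product of the quadratics
\[
x^2-(t^k+t^{-k})xz+z^2-[k]^2\qquad(0<k\le b,\ k\equiv b\bmod 2),
\]
multiplied by $x-z$ if $b$ is even. At $z=c_l$ the displayed quadratic equals $(x-c_{l+k})(x-c_{l-k})$. Hence
\begin{equation}\label{E:Sigma}
\Sigma_b(x,c_l)=\prod_{s=0}^b(x-c_{l-b+2s}).
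\end{equation}
Define the subspace $J=\bigoplus_{b\ge0}y^b\,\Sigma_b(x,z)\,\F[x,z]$ of $\F[x,y,z]$.

\begin{defn}\label{D:sweb}
The strict $R$-linear monoidal category $\SWeb_R(\som)$ is generated by the colours, the cups and caps, and the boxes $X^{(a)}$. Here $X^{(0)}=1$, and $X^{(a)}=0$ if $a<0$ or $\bar a<0$. The relations are (W1), (W3) and the following.
\begin{enumerate}
\item[(S1)] Each coloured circle equals $d$. Also $X^{(a)}\cu=\chi^{(a)}(c_n)\,\cu$ and $\ca X^{(a)}=\chi^{(a)}(c_n)\,\ca$.
\item[(S2)] $X^{(a)}X^{(b)}=\sum_c\beta_{ab}^cX^{(c)}$, where $\chi^{(a)}_{\eps\eta}\chi^{(b)}_{\eps\eta}=\sum_c\beta_{ab}^c\chi^{(c)}_{\eps\eta}$.
\item[(S3)] An $\A$-linear combination of triples with the same $i$, source and target is zero if its symbol lies in $J$.
\end{enumerate}
\end{defn}

The coefficients in (S1) and (S2) lie in $\A$ by Lemma \ref{L:integral}. That lemma is a statement about polynomials, and its proof does not use the category $\SWeb$.

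\subsection{Further relations}

\begin{lemma}\label{L:divide}
Let $k>b\ge0$, and fix $i,j$ and a coloured source. There are $\ell_{ab'c}\in\A$, with $\ell_{b,b,k-b}=1$, such that
\begin{equation}\label{E:push}
X_i^{(k)}X_j^{(b)}=\sum_{\substack{a\le b'\le b\\ a+b'+c\le k+b}}\ell_{ab'c}\;X_i^{(a)}X_j^{(b')}X_i^{(c)} .
\end{equation}
The identity obtained by reading every word backwards also holds.
\end{lemma}

\begin{proof}
The polynomial $\Sigma_b$ has total degree $b+1$, and is monic of degree $b+1$ in $x$. So the monomials $x^ay^{b'}z^c$ with $a\le b'$ form a basis of $\F[x,y,z]/J$, and reduction to this basis raises neither the total degree nor the degree in $y$. The symbol of the triple with exponents $(a,b',c)$ is $x^ay^{b'}z^c/([a]![b']![c]!)$ plus terms of smaller total degree and of degree at most $b'$ in $y$. By induction on the total degree, there are unique $\ell_{ab'c}\in\F$ making the symbols of the two sides of \eqref{E:push} congruent modulo $J$. They lie in $\A$ by Lemma \ref{L:integral}. In type $D$, each $\chi^{(a)}$ has the parity of $a$, and $J$ is graded by the parities of the degree in $y$ and of the degree in $(x,z)$. Hence all terms have the same target, and (S3) applies.

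The top homogeneous part of $\Sigma_b$ is $\prod_{s=0}^b(x-t^{b-2s}z)$. In the remainder of $x^k$ modulo this product, the coefficient of $x^b$ is the complete symmetric function
\[
h_{k-b}(t^bz,t^{b-2}z,\dots,t^{-b}z)=\qbin kb z^{k-b}.
\]
Therefore $\ell_{b,b,k-b}=\qbin kb[b]![k-b]!/[k]!=1$. Reading words backwards exchanges $x$ and $z$ in the symbols, and this preserves $J$.
\end{proof}

We use (S3) only through Lemma \ref{L:divide}, with $b\le n$ and $k\le2n$. So the presentation is finite.

\begin{example}
In type $B$, the case $k=2$, $b=1$ is the following relation; compare \cite{BER1}:
\[
X_1^{(1)}X_2^{(1)}X_1^{(1)}=X_1^{(2)}X_2^{(1)}+X_2^{(1)}X_1^{(2)}+(q+q^{-1})X_1^{(2)}+X_1^{(1)} .
\]
\end{example}

Pass to the additive envelope, let $S$ be the sum of the colours, and sum the cups, caps and boxes over their colourings. Let $\Pi\subset\End(S^{\otimes N})$ be the span of the projections onto the colourings of the $N$ strands. Then $X_i^{(a)}\Pi=\Pi X_i^{(a)}$. Put
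\[
P_i^{\le b}=\sum_{a\le b}X_i^{(a)}\Pi,\qquad P_i=P_i^{\le n}.
\]
A product of such modules means the span of all products. By (S2), $P_i$ is an algebra, and $P_iP_j=P_jP_i$ if $|i-j|>1$. Write $\cu_i$ and $\ca_i$ for a cup or cap in positions $i,i+1$. By (W3), rotation permutes the coloured boxes, and $(1\otimes f)(\cu\otimes1)=(\rot f\otimes1)(1\otimes\cu)$ by (W1). Together with (S1), this gives
\begin{equation}\label{E:slide}
P_i\cu_i=\Pi\cu_i,\qquad \ca_iP_i=\ca_i\Pi,\qquad P_{i+1}\cu_i=P_i\cu_{i+1},\qquad \cu_i\ca_i\in P_i .
\end{equation}

\begin{prop}\label{P:YB}
If $|i-j|=1$, then $P_iP_jP_i=P_jP_iP_j$.
\end{prop}

\begin{proof}
We show that $P_iP_j^{\le b}P_i\subset P_jP_iP_j$ by induction on $b$. The case $b=0$ is clear. For $b>0$, put $Q=P_i^{\le b-1}P_jP_i+P_iP_j$. By \eqref{E:push}, the module $P_iP_j^{\le b}P_i$ is spanned by coloured triples with exponents $(a,b',c)$ satisfying $a\le b'\le b$. Such a triple lies in $Q$ if $a<b$ or $c=0$. For a triple $(b,b,c)$ with $c>0$, use \eqref{E:push} with $k=b+c$. Since $\ell_{b,b,c}=1$, the triple is congruent modulo $Q$ to a combination of triples $(b,b,c')$ with $c'<c$. So $P_iP_j^{\le b}P_i\subset Q$.

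The reversed form of \eqref{E:push}, with $i$ and $j$ exchanged, gives $P_i^{\le b-1}P_j\subset P_jP_iP_j^{\le b-1}$. Thus $Q\subset P_j\,(P_iP_j^{\le b-1}P_i)+P_iP_j$, and the induction hypothesis applies.
\end{proof}

\subsection{A spanning set}\label{SS:span}

A Dyck path of length $2r$ is a function $D:\{0,\dots,2r\}\to\Z_{\ge0}$ with steps $\pm1$ and $D(0)=D(2r)=0$. Its \emph{cells} are the pairs $(i,h)$ with $1\le h<D(i)$ and $i+h$ odd. The lowest path $D_{\min}$ has no cells. The cells of the highest path form the \emph{staircase}. A cell $(i,h)$ with $h\ge2$ \emph{rests on} the cells $(i\pm1,h-1)$. This generates a partial order on the staircase, whose lower sets correspond to the Dyck paths. Adding a cell in column $i$ turns a valley at $i$ into a peak.

Define $\M_D\subset\Hom(\one,S^{\otimes2r})$ by $\M_{D_{\min}}=\Pi\,\cu^{\otimes r}$, and by $\M_D=P_i\M_{D'}$ if $D$ is obtained from $D'$ by adding a cell in column $i$. The order in which cells are added does not matter, because distant $P_i$ commute. Write $\M_r$ for the module of the highest path.

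\begin{lemma}\label{L:stable}
If $D$ has no valley at $i$, then $P_i\M_D=\M_D$.
\end{lemma}

\begin{proof}
We induct on the number of cells. Suppose first that $D(i-1)=D(i+1)=0$. No box touches the cup in positions $i,i+1$, so $\M_D=\Pi\cu_i\M'$ for some module $\M'$. By \eqref{E:slide},
\begin{equation}\label{E:tooth}
P_i\M_D=\M_D\qquad\text{and}\qquad P_iP_{i\pm1}\M_D=P_{i\pm1}\M_D .
\end{equation}
At any other peak we have $\M_D=P_i\M_{D'}$, and the claim is clear.

Suppose that $D$ increases through $i$; the decreasing case is symmetric. Let $j>i$ be the next peak, and remove its cell to obtain $D'$, so $\M_D=P_j\M_{D'}$. If $j>i+1$, commute $P_i$ past $P_j$ and use induction. If $j=i+1$, then $D'$ has a peak at $i$. If this peak has height one, apply \eqref{E:tooth} to $D'$. Otherwise remove its cell to obtain $D''$, which increases through $i+1$. Proposition \ref{P:YB} and induction give
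\[
P_i\M_D=P_iP_{i+1}P_i\M_{D''}=P_{i+1}P_iP_{i+1}\M_{D''}=P_{i+1}P_i\M_{D''}=\M_D.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:all}
We have $\Hom(\one,S^{\otimes2r})=\M_r$, and $\Hom(\one,S^{\otimes N})=0$ for odd $N$.
\end{lemma}

\begin{proof}
The generators preserve the parity of the number of strands. So it suffices to show that the family $(\M_r)$ is closed under composition with generators. The highest path has no valley, so $\M_r$ is stable under every $P_i$. Since $\cu_i=(\cu_i\ca_i)\cu_{i+1}$ and $\ca_i=\ca_{i+1}(\cu_i\ca_i)$, we need only consider the rightmost cup and cap. For $r\ge2$,
\[
\M_r=P_rP_{r+1}\cdots P_{2r-2}\,\cu_{2r-1}\M_{r-1}.
\]
This deals with the cup. Move all factors $\Pi$ into $P_{2r-2}$. The cap $\ca_{2r-1}$ passes the boxes in positions $r,\dots,2r-3$, and \eqref{E:slide} gives
\[
\ca_{2r-1}P_{2r-2}\cu_{2r-1}=\ca_{2r-1}P_{2r-1}\cu_{2r-2}=\ca_{2r-1}\Pi\cu_{2r-2}\subset\Pi .
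\]
Hence $\ca_{2r-1}\M_r\subset\M_{r-1}$. For $r=1$ use the circle relation.
\end{proof}

\begin{defn}\label{D:basis}
Let $\pi$ be a function from the staircase to $\{0,\dots,n\}$, and let $\beps=(\eps_1,\dots,\eps_r)$ be colours. Start with $r$ adjacent cups whose left legs have colours $\eps_1,\dots,\eps_r$. Apply $X_i^{(\pi(i,h))}$ for each cell $(i,h)$, working upwards. Call the result $w(\pi,\beps)$. The pair $(\pi,\beps)$ is a \emph{coloured plane partition} if
\begin{enumerate}
\item[(i)] $\pi(B)\le\pi(B')$ whenever $B$ rests on $B'$, and
\item[(ii)] $\eps_k=\eps_{k+1}$ whenever $\pi(2k,1)=n$.
\end{enumerate}
\end{defn}

For example, when $r=3$ these webs have the form $X_3^{(a)}X_2^{(b)}X_4^{(c)}(\cu\otimes\cu\otimes\cu)$ with $a\le b$ and $a\le c$.

\begin{prop}\label{P:span}
The webs $w(\pi,\beps)$ of coloured plane partitions span $\Hom(\one,S^{\otimes2r})$.
\end{prop}

\begin{proof}
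By Lemma \ref{L:all}, the $w(\pi,\beps)$ with arbitrary $\pi$ and $\beps$ span. If (ii) fails, then we are in type $D$ and the box at $(2k,1)$ has kind $Y$ and label $n$, so the web is zero.

Order the functions $\pi$ lexicographically, reading the rows of the staircase from the top. Suppose that $B$ in column $i$ rests on $B'$ in column $j$, with $k=\pi(B)>b=\pi(B')$. Let $D$ be the path whose cells are those strictly below $B$ in the partial order, except $B'$. Then
\[
w(\pi,\beps)=U\,X_i^{(k)}X_j^{(b)}\,w',\qquad w'\in\M_D,
\]
where $U$ is the product of the boxes in the remaining cells. The path $D$ has a valley at $j$, so it has none at $i$. By \eqref{E:push} and Lemma \ref{L:stable},
\[
w(\pi,\beps)\in\sum_{a\le b'\le b}U\,X_i^{(a)}X_j^{(b')}\M_D .
\]
The right side is spanned by webs $w(\pi',\beps')$ in which $\pi'(B)<\pi(B)$ and only labels below $B$ have otherwise changed. So $\pi'<\pi$, and we conclude by induction.
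\end{proof}

\section{Representation theory of the quantum spin group}

\subsection{The spin representation}

We normalize the quantum group as in \cite{BW}. The simple roots are $\alpha_j=\mathbf e_j-\mathbf e_{j+1}$ for $j<n$, together with $\alpha_n=\mathbf e_n$ in type $B$ and $\alpha_n=\mathbf e_{n-1}+\mathbf e_n$ in type $D$. We have $q_\alpha=q$ for the short simple root in type $B$, and $q_\alpha=q^2$ otherwise. The coproduct is
\[
\Delta(E_\alpha)=E_\alpha\otimes1+K_\alpha\otimes E_\alpha,\qquad \Delta(F_\alpha)=1\otimes F_\alpha+F_\alpha\otimes K_\alpha^{-1}.
\]
Morphisms in $\Rep_R$ preserve weights and commute with all divided powers $E_\alpha^{(k)}$ and $F_\alpha^{(k)}$.

The module $S$ has a basis $s_\mu$ indexed by $\mu\in\{\pm\frac12\}^n$, with $E_\alpha s_\mu=s_{\mu+\alpha}$ and $F_\alpha s_\mu=s_{\mu-\alpha}$ \cite[5A.1]{Jan}. Here $s_\nu=0$ if $\nu$ is not a weight. We regard $\mu$ as a sequence of signs, and call the $j$-th sign the $j$-th \emph{layer}. In type $D$, the summand $S^\pm$ is spanned by the vectors whose signs have product $\pm$. The involution $\sigma$ which reverses the last layer exchanges $S^+$ and $S^-$, and conjugates the generators for $\alpha_{n-1}$ into those for $\alpha_n$.

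A basis vector $s_{\mu_1}\otimes\dots\otimes s_{\mu_N}$ is a \emph{dominant path} if every partial sum $\mu_1+\dots+\mu_i$ is dominant.

\begin{lemma}\label{L:paths}
Over any $R$, a nonzero invariant in $S^{\otimes N}$ has a nonzero coefficient at some dominant path.
\end{lemma}

\begin{proof}
Say that $w$ has \emph{level} $\lambda$ if $E_\alpha^{(k)}w=0$ for all simple $\alpha$ and all $k\ge0$ with $k>\langle\lambda,\alpha^\vee\rangle$. If $w\ne0$ has level $\lambda$, then $\lambda$ is dominant, as we see by taking $k=0$. Invariants have level $0$.

Let $w=\sum_\nu s_\nu\otimes w_\nu\ne0$ have level $\lambda$, and choose $\mu$ maximal with $w_\mu\ne0$. By induction on $N$, it suffices to show that $w_\mu$ has level $\lambda+\mu$. For $k\ge1$, the $s_\nu$-component of $E_\alpha^{(k)}w$ is
\[
u\,E_\alpha^{(k)}w_\nu+u'\,E_\alpha^{(k-1)}w_{\nu-\alpha}
\]
with $u,u'$ units. If $\langle\mu,\alpha^\vee\rangle=0$, take $\nu=\mu$. If $\langle\mu,\alpha^\vee\rangle=-1$, take $\nu=\mu+\alpha$ and use $w_{\mu+\alpha}=0$. If $\langle\mu,\alpha^\vee\rangle=1$, take first $\nu=\mu-\alpha$ and then $\nu=\mu$. Each case gives the required vanishing.
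\end{proof}

\subsection{Generating intertwiners}

One layer of $S\otimes S$ has a basis $v_{++},v_{--},v_{+-},v_{-+}$. Let $\phi$ kill the first two vectors and exchange the last two; we call this exchange a \emph{flip}. Let $\kappa$ be diagonal with entries $1,1,t^{-1},t$. Separating the first layer, and marking objects of rank $n-1$ by a prime, define
\begin{equation}\label{E:model}
\cu=(v_{+-}+gt^{n-1}v_{-+})\otimes\cu',\quad
\ca=(g^{-1}t^{1-n}v_{+-}^*+v_{-+}^*)\otimes\ca',\quad
C=\phi\otimes1+\kappa\otimes C'.
\end{equation}
In rank zero, $\cu=\ca=1$ and $C=c_0$. Note that $C$ is a symmetric matrix over $\F$, and that $\ca$ is proportional to the transpose of $\cu$. In type $D$ we have $c_0=0$, so $C$ reverses both colours. Relation (W1) holds layer by layer, and each coloured circle equals $d$.

\begin{lemma}\label{L:equivariant}
The maps $\cu,\ca,C$ are intertwiners over $\F$. In type $D$ they commute with $\sigma$.
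\end{lemma}

\begin{proof}
All three preserve weights. For $j<n$, the generators for $\alpha_j$ act only on layers $j$ and $j+1$. These two layers of $S$ consist of a doublet $u=(+,-)$, $u'=(-,+)$ and two invariant vectors $o=(+,+)$, $o'=(-,-)$. The vector $\xi=u\otimes u'+t\,u'\otimes u$ is invariant, and so is its transpose. This proves the claim for $\cu$ and $\ca$.

For $C$ we must consider $\kappa\otimes\kappa$ and $\phi\otimes1+\kappa\otimes\phi$ on the two layers. The first is a scalar on the tensor product of any two of the three summands. The second swaps the factors when exactly one of them lies in the doublet. It kills $o\otimes o$ and $o'\otimes o'$, and sends $o\otimes o'$ to $t^{-1}\xi$ and $o'\otimes o$ to $\xi$. On the square of the doublet it is given by the transposes of the last two maps. So both operators are equivariant.

In type $B$, the generators for $\alpha_n$ act only on the last layer. There $v_{+-}-qv_{-+}$ and its transpose are invariant, and $C=c_0+\cu\ca$ in rank one. In type $D$, the three maps commute with $\sigma$ because $g=1$ and $c_0=0$. This reduces $\alpha_n$ to $\alpha_{n-1}$.
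\end{proof}

We will use the identities
\begin{equation}\label{E:ids}
c_{u+v}-c_{u-v}=[v]\delta_u,\qquad t^{\pm a}c_k=c_{k-a}+[a](gt^k)^{\pm1}.
\end{equation}
The first one gives, for every $u\in\Z$,
\begin{equation}\label{E:values}
Y_a(c_{2u-a+1})=\qbin ua\,\delta_u\delta_{u-1}\cdots\delta_{u-a+1}.
\end{equation}
In type $B$ we also have $c_{-1-k}=c_k$ and $\delta_{-1-k}=-\delta_k$. In particular $[a]Y_a=(x-c_{a-1})Y_{a-1}$ in that type.

On $v_{++}$ and $v_{--}$, the operator $C$ acts as $C'$. On the span of $v_{+-}$ and $v_{-+}$ it acts as $G(C')$, where
\begin{equation}\label{E:block}
G(x)=\begin{pmatrix}t^{-1}x&1\\1&tx\end{pmatrix},\qquad
G(c_k)=c_{k-1}+\Theta_k,\qquad \Theta_k=\begin{pmatrix}(gt^k)^{-1}&1\\1&gt^k\end{pmatrix}.
\end{equation}
The eigenvalues of $G(c_k)$ are $c_{k-1}$ and $c_{k+1}$, and $(1,gt^k)$ is an eigenvector for $c_{k+1}$. By induction, $C$ is diagonalizable with eigenvalues $c_k$, $|k|\le n$, and
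\begin{equation}\label{E:cupeig}
C\cu=c_n\cu,\qquad\ca C=c_n\ca.
\end{equation}
In type $D$, the eigenvalues on $S^\eps\otimes S^\eta\oplus S^{-\eps}\otimes S^{-\eta}$ are those with $\eta=(-1)^k\eps$.

\subsection{Divided powers}

Define $X^{(a)}$ on $S^\eps\otimes S^\eta$ to be $\chi^{(a)}_{\eps\eta}(C)$, and let $X^{(a)}=0$ for $a<0$. In type $D$ write $X^{(a)}=Y^{(a)}+Z^{(a)}$, according to the kind of the box.

\begin{lemma}\label{L:rec}
Let $W$ stand for $X$ in type $B$, and for $Y$ or $Z$ in type $D$. In terms of the operators of rank $n-1$, the operator $W^{(a)}$ acts as $W^{(a)}$ on $v_{++}$ and $v_{--}$, and as
\[
\begin{pmatrix}W_-^{(a)}&W^{(a-1)}\\W^{(a-1)}&W_+^{(a)}\end{pmatrix}
\]
on the span of $v_{+-}$ and $v_{-+}$. Here
\[
X_\pm^{(a)}=t^{\pm a}X^{(a)}+(gt^{a-1})^{\pm1}X^{(a-1)},\quad
Y_\pm^{(a)}=t^{\pm a}Z^{(a)},\quad
Z_\pm^{(a)}=t^{\pm a}Y^{(a)}+t^{\pm(a-1)}Y^{(a-2)}.
\]
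\end{lemma}

\begin{proof}
The case $a\le0$ is clear. For $a\ge1$ we claim that
\begin{equation}\label{E:YG}
Y_a(G(x))=\frac{Y_{a-1}(x)}{[a]}\begin{pmatrix}t^{-a}x-c_0&[a]\\ {[a]}&t^ax-c_0\end{pmatrix}.
\end{equation}
It suffices to check this at $x=c_k$ for $k\equiv a\bmod2$. By \eqref{E:ids}, the matrix on the right is then $c_{k-a}-c_0+[a]\Theta_k$. On the two eigenvectors of $\Theta_k$, the claim becomes $[a]Y_a(c_{k\pm1})=(c_{k\pm a}-c_0)Y_{a-1}(c_k)$, which follows from \eqref{E:values}.

In type $B$, the lemma follows from \eqref{E:YG}, using $[a]Y_a=(x-c_{a-1})Y_{a-1}$ and $t^{\pm a}c_{a-1}=c_0+[a](gt^{a-1})^{\pm1}$. In type $D$, deleting a layer $v_{+-}$ or $v_{-+}$ changes whether the two colours agree. The formula for $Y^{(a)}$ is then \eqref{E:YG} with $c_0=0$. The formula for $Z^{(1)}$ is \eqref{E:block}. For $a\ge2$, multiply out $Z_a(G)=G\,Y_{a-1}(G)/[a]$, using
\[
[a][a-1]Y_a=(x^2-[a-1]^2)Y_{a-2}\qquad\text{and}\qquad 1+t^{\pm a}[a-1]=t^{\pm(a-1)}[a].\qedhere
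\]
\end{proof}

In rank zero, $X^{(0)}=1$ and all other $X^{(a)}$ vanish. Induction on $n$ now gives the following.

\begin{cor}\label{C:flip}
The matrix of $X^{(a)}$ has entries in $\A$. An entry vanishes unless its two basis vectors differ by at most $a$ flips; in type $D$ the number of flips must also have the parity of $a$. If the two vectors differ by exactly $a$ flips, the entry is a unit.
\end{cor}

\section{Existence of the functor}

\subsection{Deriving relations}

\begin{lemma}\label{L:rot}
For all $a\in\Z$, we have $\rot X^{(a)}=X^{(n-a)}$ in type $B$. In type $D$ we have $\rot Y^{(a)}=Y^{(n-1-a)}$ and $\rot Z^{(a)}=Z^{(n-a)}$.
\end{lemma}

\begin{proof}
This is clear in rank zero. Decompose an operator $f$ along the first layer as in Lemma \ref{L:rec}. By \eqref{E:model}, rotation exchanges the entries at $v_{++},v_{--}$ with the two off-diagonal entries, applying $\rot'$ to each. On the remaining entries it gives $(\rot f)_\pm=(gt^{n-1})^{\pm1}\rot'(f_\mp)$. By induction, the exchanged entries are as required, and
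\begin{align*}
(\rot X^{(a)})_\pm&=t^{\pm(n-a)}X^{(n-a)}+(gt^{n-a-1})^{\pm1}X^{(n-a-1)}=X_\pm^{(n-a)},\\
(\rot Y^{(a)})_\pm&=t^{\pm(n-1-a)}Z^{(n-1-a)}=Y_\pm^{(n-1-a)},\\
(\rot Z^{(a)})_\pm&=t^{\pm(n-a)}Y^{(n-a)}+t^{\pm(n-a-1)}Y^{(n-a-2)}=Z_\pm^{(n-a)}.\qedhere
\end{align*}
\end{proof}

In particular, a box with $\bar a<0$ acts as zero. The first assertion of the next lemma is due to Wenzl \cite{Wen2}. We check it in our conventions.

\begin{lemma}\label{L:band}
Let $\{i,j\}=\{1,2\}$. On $S^{\otimes3}$ we have $C_i^2C_j-[2]C_iC_jC_i+C_jC_i^2=C_j$. If $C_iu=c_lu$, then $C_j^bu$ is a sum of eigenvectors of $C_i$ with eigenvalues among $c_{l-b},c_{l-b+2},\dots,c_{l+b}$. A combination of triples whose symbol lies in $J$ acts as zero.
\end{lemma}

\begin{proof}
Put $\Gamma(A,B)=A^2B-[2]ABA+BA^2$. In rank zero the first claim is $(2-[2])c_0^3=c_0$, which holds. In general, write $C_i=\phi_i+\kappa_iC_i'$ and $\phi=\phi^++\phi^-$, where $\phi^+v_{-+}=v_{+-}$ and $\phi^-v_{+-}=v_{-+}$. Then
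\[
\kappa_i\phi_i^\pm=t^{\mp2}\phi_i^\pm\kappa_i,\qquad \kappa_j\phi_i^\pm=t^{\pm1}\phi_i^\pm\kappa_j,\qquad\phi_i^\pm\phi_j^\mp=0,
\]
and likewise with $i$ and $j$ exchanged. Expand $\Gamma(C_i,C_j)$ in the noncommuting variables $C_i'$ and $C_j'$. By these rules, the coefficients of $C_i'$, $C_i'^2$, $C_i'C_j'$ and $C_j'C_i'$ vanish. The constant term is $\Gamma(\phi_i,\phi_j)=\phi_j$. The coefficient of $C_j'$ is $\Gamma(\phi_i,\kappa_j)=(1-\kappa_i^2)\kappa_j$. The cubic terms give $\kappa_i^2\kappa_jC_j'$ by induction. The total is $C_j$.

Applied to $u$, the relation reads $(C_i-c_{l+1})(C_i-c_{l-1})C_ju=0$. Iterating proves the second claim. By \eqref{E:Sigma}, we get $\Sigma_b(C_i,c_l)C_j^bu=0$. Since $C_i$ is diagonalizable, the last claim follows.
\end{proof}

\subsection{Integrality of the coefficients}

\begin{lemma}\label{L:integral}
The following lie in $\A$: the values $\chi^{(a)}_{\eps\eta}(c_k)$ for $k\ge0$ and $\eta=(-1)^k\eps$; the coefficients $\beta_{ab}^c$; and the coefficients $\ell_{ab'c}$ defined by the congruence of symbols in Lemma \ref{L:divide}.
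\end{lemma}

\begin{proof}
None of these scalars depends on $n$, so we may choose the rank. The first is the eigenvalue of $X^{(a)}$ on $\cu$ in rank $k$, and $\cu$ has a coefficient equal to $1$.

For $\ell_{ab'c}$, we may assume by symmetry that $(i,j)=(1,2)$. Take $n>k+b$. By Lemma \ref{L:band}, the identity \eqref{E:push} holds for operators over $\F$. Its left side has entries in $\A$. So it suffices to find matrix entries on which the triples of the right side give a matrix invertible over $\A$.

For exponents $(a,b',c)$ with $a\le b'$, consider an entry between two basis vectors of $S^{\otimes3}$ with
\[
\begin{array}{rl}
a\ \text{layers}&(-,-,+)\to(+,-,-),\\
b'-a\ \text{layers}&(-,-,+)\to(-,+,-),\\
c\ \text{layers}&(-,+,-)\to(+,-,-).
\end{array}
\]
The other layers are unchanged, and are chosen to give the source its prescribed colours. By Corollary \ref{C:flip}, a triple $(a_1,b_1,c_1)$ has a nonzero entry here only if $a_1\ge a$, $b_1\ge b'$ and $a_1+c_1\ge a+c$. For the triple $(a,b',c)$ itself there is exactly one way to distribute the flips, and each box makes its maximal number of flips. So that entry is a unit, and the matrix is triangular with unit diagonal. The same argument, using only the triples $(0,0,c)$, applies to $\beta_{ab}^c$.
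\end{proof}

\begin{prop}\label{P:functor}
The maps $\cu,\ca,X^{(a)}$ define a monoidal functor $\Phi_R:\SWeb_R(\som)\to\Rep_R$.
\end{prop}

\begin{proof}
They have entries in $\A$, so it suffices to check equivariance and the relations over $\F$. Equivariance is Lemma \ref{L:equivariant}. Relations (W1) and (S1) follow from \eqref{E:model} and \eqref{E:cupeig}, and (S2) holds by definition. Relations (W3) and (S3) are Lemmas \ref{L:rot} and \ref{L:band}.
\end{proof}

\subsection{Exterior powers}\label{SS:ext}

We recall two classical facts. They hold over $\F$ because characters are unchanged by quantization; see \cite[Chapter 5]{Jan} and \cite[\S3]{BW}. First, $S\otimes S$ is $\bigoplus_{j=0}^n\Lambda^j$ in type $B$ and $\bigoplus_{j=0}^m\Lambda^j$ in type $D$. Second, for $0\le i,j,k\le m$, the space $\Hom_{O(m)}(\Lambda^i\otimes\Lambda^j,\Lambda^k)$ has dimension one if $(i,j,k)$ is admissible, and is zero otherwise. For $SO(m)$ one adds the dimensions for $k$ and $m-k$. So for $i,j,k\le n$, with $i+j+k$ even in type $D$,
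\begin{equation}\label{E:mult}
\dim\Hom_{\som}(\Lambda^i\otimes\Lambda^j,\Lambda^k)=
\begin{cases}
\text{the number of colours}&\text{if }i+j+k\ge m,\\
1&\text{if $i+j+k<m$ and $(i,j,k)$ is admissible},\\
0&\text{otherwise.}
\end{cases}
\end{equation}
Here $\Lambda^n$ means $\Lambda^{n^+}\oplus\Lambda^{n^-}$ in type $D$.

Let $\A'=\A[d^{-1}]$, and let $p_k$ be the projection onto the $c_k$-eigenspace of $C$. For $0\le k\le n$, put $f_k^\pm=p_k$ in type $B$. In type $D$, put $f_k^\pm=p_k\pm p_{-k}$ for $k>0$, and put $f_0^+=p_0$ and $f_0^-=0$. On $S^\eps\otimes S^\eta$ we have
\begin{equation}\label{E:spectral}
X^{(a)}=\sum_{0\le k\le n,\ \eta=(-1)^k\eps}\chi^{(a)}_{\eps\eta}(c_k)\,f_k^{(-1)^a}.
\end{equation}
By \eqref{E:values}, the first nonzero term has $k=a$, except for kind $Y$ in type $D$, where $k=a+1$. Its coefficient is $\delta_0\cdots\delta_{k-1}$ in type $B$ and $\delta_1\cdots\delta_{k-1}$ in type $D$, and so divides $d$. Thus \eqref{E:spectral} is a triangular change of basis, invertible over $\A'$. In particular all $f_k^\pm$ are defined over $\A'$. The idempotent $f_k^+$ preserves colours. In type $D$, for $k>0$, the map $f_k^-$ reverses both colours and has square $f_k^+$.

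In type $B$, let $\Lambda^j$ be the image of $p_{n-j}$, with inclusion $\spl_j$ and projection $\mrg_j$. In type $D$, for $j<n$, let $\Lambda^j$ be the image of $f^+_{n-j}$ on $S^+\otimes S$, with inclusion $\spl_j^+$ and projection $\mrg_j^+$. Put $\spl_j^-=f^-_{n-j}\spl_j^+$ and $\mrg_j^-=\mrg_j^+f^-_{n-j}$. Let $\Lambda^{n^\eps}$ be the image of $p_0$ on $S^\eps\otimes S^\eps$. For other rings in which $d$ is invertible, extend scalars from $\A'$.

The vector with $v_{++}$ in the first $j$ layers and a cup in the others is a highest weight vector. It has weight $\mathbf e_1+\dots+\mathbf e_j$ and eigenvalue $c_{n-j}$. In type $D$ its coloured components, and their images under $\sigma$, are also highest weight vectors. By the decomposition of $S\otimes S$, our modules are therefore forms of the quantum exterior powers. By \eqref{E:cupeig}, we may identify $\Lambda^0$ with the unit object so that $\spl_0=\cu$ and $d\,\mrg_0=\ca$.

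For morphisms $f,h,h'$ on two strands, put
\[
\tau(f,h,h')=f\,(1\otimes\ca\otimes1)(h\otimes h').
\]
Bending one outer strand downwards turns $f_1h'_2h_1$ into $\tau(f,h,\rot h')$, and turns $f_2h_1h'_2$ into $\tau(f,\rot^{-1}h,h')$. This uses only (W1).

\begin{prop}\label{P:functor2}
If $d\in R^\times$, these maps define a monoidal functor $\Phi_R:\Web_R(\som)\to\Fund_R(\som)$.
\end{prop}

\begin{proof}
It suffices to check the relations over $\F$. Relation (W2) holds by construction. By \eqref{E:spectral}, the morphism \eqref{E:Xweb} maps to $X^{(a)}$, so (W3) holds. The vanishing in (W4) follows from \eqref{E:mult}.

It remains to compare the two colourings of $T_{ij}^k$ in type $D$, for admissible $(i,j,k)$ with $i+j+k<2n$. Then $i,j,k<n$, and the difference of the two triangles is
\[
(\mrg_k^+-\mrg_k^-)(1\otimes\ca\otimes1)\big((\spl_i^++\spl_i^-)\otimes(\spl_j^++\spl_j^-)\big).
\]
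This factors through $\tau(p_{k-n},p_{n-i},p_{n-j})$, which we show is zero.

The operators $Y^{(a)}$ and $Z^{(a)}$ span $\F[C]$, so rotation preserves $\F[C]$. We have $C_2^b\cu_1=(\rot C^b)_1\cu_2$. By \eqref{E:cupeig} and Lemma \ref{L:band}, it follows that $p_l\rot C^b=0$ for $l<n-b$. So rotation maps the span of $1,C,\dots,C^j$ into the span of $p_{n-j},\dots,p_n$, and onto it by dimension. Hence $\rot^{-1}p_{n-j}$ is a polynomial in $C$ of degree at most $j$. Since $(n-i)-(k-n)>j$, Lemma \ref{L:band} gives $(p_{k-n})_1(\rot^{-1}p_{n-j})_2(p_{n-i})_1=0$, as required.
\end{proof}

\section{Proof of the equivalence}

\subsection{Fullness and faithfulness for spin webs}

A basis vector of weight zero in $S^{\otimes2r}$ is a tuple $\gamma=(\gamma_1,\dots,\gamma_n)$ of closed walks, where $\gamma_j(i)$ is the sum of the first $i$ signs in layer $j$. A flip of layer $j$ in positions $i,i+1$ changes $\gamma_j(i)$ by $\pm2$ and changes nothing else. The tuple is a dominant path if and only if
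\[
\gamma_1\ge\dots\ge\gamma_n\ge0\quad\text{in type $B$},\qquad \gamma_1\ge\dots\ge\gamma_{n-1}\ge|\gamma_n|\quad\text{in type $D$}.
\]

Given a coloured plane partition, let $D_j$ be the Dyck path whose cells are those with $\pi\ge j$. Put $\gamma(\pi,\beps)=(D_1,\dots,D_n)$, except that in type $D$ we multiply $D_n$ by $\eps_k$ on the interval $[2k-2,2k]$. Condition (ii) of Definition \ref{D:basis} says that this sign is constant between consecutive zeros of $D_n$. So $(\pi,\beps)\mapsto\gamma(\pi,\beps)$ is a bijection onto the dominant paths of weight zero.

Put $n'=n$ in type $B$ and $n'=n-1$ in type $D$. The \emph{height} of $\gamma$ is $(\sum_i\gamma_1(i),\dots,\sum_i\gamma_{n'}(i))$. We order heights lexicographically.

\begin{prop}\label{P:lead}
The vector $\Phi_R\,w(\pi,\beps)$ is a unit multiple of $\gamma(\pi,\beps)$ plus terms of smaller height.
\end{prop}

\begin{proof}
Expand the vector as a sum over \emph{histories}. A history consists of a term of the product of cups and, for each cell $B$, a set of at most $\pi(B)$ layers flipped there. Every layer starts weakly below $D_{\min}$.

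Let $j\le n'$, and consider a history which ends with $\gamma_l=D_l$ for all $l<j$. We claim that $\gamma_j\le D_j$ pointwise, with equality only if layer $j$ starts at $D_{\min}$ and is flipped upwards at every cell of $D_j$. By induction, each cell $B$ already flips the layers $1,\dots,\min(\pi(B),j-1)$. So only the cells of $D_j$ can flip layer $j$. Each of them raises it by at most $2$ in its own column, and the claim follows.

Thus every history has smaller height unless $\gamma_j=D_j$ for all $j\le n'$. In type $B$ this determines the history. In type $D$, the last layer must start as $\eps_kD_{\min}$ on the $k$-th cup, because of the colours. The cells with $\pi(B)<n$ cannot flip it, and those with $\pi(B)=n$ must flip it, by parity. These flips are possible by condition (ii), and they produce the last entry of $\gamma(\pi,\beps)$. In both types, the one remaining history starts with coefficient $1$ and makes exactly $\pi(B)$ flips at each cell $B$. Its coefficient is a unit by Corollary \ref{C:flip}.
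\end{proof}

\begin{proof}[Proof of Theorem \ref{T:spin}]
Send an invariant in $S^{\otimes2r}$ to its list of coefficients at the dominant paths of weight zero. This map is injective by Lemma \ref{L:paths}. By Proposition \ref{P:lead}, it sends the vectors $\Phi_R\,w(\pi,\beps)$ to the columns of a triangular matrix with unit diagonal. Hence these vectors form a basis of the invariants. The webs $w(\pi,\beps)$ span by Proposition \ref{P:span}, so $\Phi_R$ is bijective on $\Hom(\one,S^{\otimes2r})$. For odd tensor powers both sides are zero. Using (W1), every other morphism space can be bent into one of these.
\end{proof}

In particular, morphism spaces between tensor powers of $S$ commute with extension of scalars. The same then holds for their direct summands.

\subsection{Reduction to the spin subcategory}

\begin{proof}[Proof of Theorem \ref{T:main}]
Both sides commute with extension of scalars, so we may take $R=\A'$. In $\Web_R(\som)$, the coloured morphisms $\spl_j\mrg_j$ have the same span $P$ as the boxes \eqref{E:Xweb}, by the triangularity noted after \eqref{E:spectral}. By (W3), $P$ is stable under $\rot^{\pm1}$.

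We first show that $\Phi_R$ is injective on the span of $\tau(P,P,P)$. This module is spanned by the colourings of $\spl_kT_{ij}^k(\mrg_i\otimes\mrg_j)$. By (W2), it suffices to treat the triangles $T_{ij}^k$ for each $(i,j,k)$ separately. After bending, the staircase webs with $r=3$ lie in $\tau(P,P,P)$. So by Theorem \ref{T:spin}, the image of $\tau(P,P,P)$ spans $\Hom(S^{\otimes4},S^{\otimes2})$. Consequently the images of the coloured triangles $T_{ij}^k$ span $\Hom(\Lambda^i\otimes\Lambda^j,\Lambda^k)$. By \eqref{E:mult}, the number of triangles left after imposing (W4) equals the rank of this module. Their images are therefore linearly independent.

It follows that (S3) holds in $\Web_R(\som)$, because it holds in $\Rep_R$ and triples bend into $\tau(P,P,P)$. Relations (S1) and (S2) follow from (W2). The boxes with $\bar a<0$ vanish because all their coefficients in \eqref{E:Xweb} do. So there is a monoidal functor $\Psi:\SWeb_R(\som)\to\Web_R(\som)$, and $\Phi_R\Psi$ is the functor of Theorem \ref{T:spin}.

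In a web with only colours on its boundary, every edge with a positive label runs from a merge to a split. Shrinking these edges expresses the web in cups, caps and elements of $P$. So $\Psi$ is full. Since $\Phi_R\Psi$ is fully faithful, $\Phi_R$ is fully faithful on tensor products of colours. By (W2), every object is a retract of such a product, so $\Phi_R$ is fully faithful. It is essentially surjective by definition.
\end{proof}

\subsection{Tilting modules}

We use the following standard facts, valid over any field and for any $q$; see \cite{Kan} for tensor products and \cite{AST} for an account of the rest. Tilting modules are closed under tensor products and summands, and are determined by their characters. Minuscule modules are tilting. For each dominant $\lambda$ there is an indecomposable tilting module $T(\lambda)$ of highest weight $\lambda$. It is a summand of every tilting module in which $\lambda$ is a maximal weight, and every indecomposable tilting module has this form. Finally, let $T$ be tilting. Then any map to $T$ from the Weyl module $\Delta(\lambda)$ extends to $T(\lambda)$, and any map from $T$ to the dual Weyl module $\nabla(\lambda)$ lifts to $T(\lambda)$.

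\begin{proof}[Proof of Corollary \ref{C:tilt}]
(a) Each generator is a summand of $S$ or of $S\otimes S$, so it is tilting. It has a Weyl character, so it is a Weyl module. Every dominant weight is the highest weight of a tensor product of generators. Now apply Theorem \ref{T:main}.

(b) Suppose that all these Weyl modules are tilting. Comparing characters shows that $\one$ is a summand of $S^\eps\otimes S^{\eps^*}$. By Theorem \ref{T:spin}, the inclusion and projection are multiples of $\cu$ and $\ca$. So $d\ne0$.

(c) We must show that each indecomposable summand of $S\otimes T$ occurs in a tensor power of $S$. Every $T(\lambda)$ is a summand of a tensor product of modules $T(\varpi)$ with $\varpi$ fundamental. So we may assume that $T=T(\varpi)$, with $\varpi$ not a spin weight. The summands of $S\otimes T$ are then modules $T(\lambda)$ with all $|\lambda_l|\in\{\frac12,\frac32\}$.

Let the first $j$ coordinates of $\lambda$ be those of absolute value $\frac32$. Let $s$ be the spin basis vector of rank $n-j$ with weight $(\lambda_{j+1},\dots,\lambda_n)$. Define $u\in S^{\otimes3}$ to have three copies of the sign of $\lambda_l$ in each layer $l\le j$, and to be $\cu\otimes s$ in the other layers. Define a functional $\psi$ to be the dual basis vector in the first $j$ layers, and $s^*\otimes\ca$ in the others. Then $u$ is killed by all $E_\alpha^{(k)}$ with $k>0$, and $\psi$ vanishes on the images of all $F_\alpha^{(k)}$ with $k>0$. Also $\psi(u)=1$ by (W1). We obtain maps $\Delta(\lambda)\to S^{\otimes3}\to\nabla(\lambda)$, and hence maps $T(\lambda)\to S^{\otimes3}\to T(\lambda)$, whose composite is nonzero in weight $\lambda$. This endomorphism of $T(\lambda)$ is not nilpotent, so it is invertible. Thus $T(\lambda)$ is a summand of $S^{\otimes3}$.
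\end{proof}

\subsection{The orthogonal group}

Let $m=2n$. As in \cite[\S3.1]{BW}, the algebra $U_R(\om)$ is obtained by adjoining a group-like involution $\sigma$ which implements the diagram automorphism. It acts on $S$ by reversing the last layer. Conjugation by $\sigma$ reverses all the colours of a web in $\SWeb_R(\som)$. So, by Theorem \ref{T:spin}, the $U_R(\om)$-invariants in $S^{\otimes2r}$ have the basis
\begin{equation}\label{E:orbits}
\Phi_R\,w(\pi,\beps)+\Phi_R\,w(\pi,-\beps)\qquad(r\ge1),
\end{equation}
with one element for each pair of opposite coloured plane partitions.

\begin{proof}[Proof of Theorem \ref{T:orth}]
We may take $R=\A[(2d)^{-1}]$. All the projections $p_k$ are then defined over $R$. Let $\Lambda^j$ be the image of $p_{n-j}$, for $0\le j\le m$. For $j<n$, the element $\sigma$ acts by $+1$ on the highest weight vector of $\Lambda^j$, and by $-1$ on that of $\Lambda^{m-j}$. So these are the exterior powers of \cite{BW}. The relations hold by Lemma \ref{L:rot} and the multiplicities for $O(m)$ recalled in Section \ref{SS:ext}. This defines the functor.

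Let $P$ be the span of the $\spl_j\mrg_j$, which is also the span of the $Y^{(a)}$ and $Z^{(a)}$. A connected coloured web is determined by the labels and kinds of its boxes, up to reversing all colours. So the image of $\tau(P,P,P)$ contains the sum of each coloured triangle of boxes and its reverse. It therefore spans $\Hom_{U_R(\om)}(S^{\otimes4},S^{\otimes2})$. There is one triangle $T_{ij}^k$ for each admissible triple. As in the proof of Theorem \ref{T:main}, the functor is thus injective on the span of $\tau(P,P,P)$. So every linear relation in $P_1P_2P_1$, or in $P_2P_1P_2$, which holds for modules also holds in $\Web_R(\om)$.

Put $X^{(a)}=Y^{(a)}+Z^{(a)}$. The complementary idempotents $Z_i^{(0)}$ and $Y_i^{(0)}$ record whether strands $i$ and $i+1$ have the same colour. By the previous paragraph they commute with one another, and an adjacent box $X^{(a)}$ preserves or exchanges them according to the parity of $a$. Let $\Pi$ be the algebra they generate. It is spanned by idempotents indexed by colourings up to reversal, and $X_i^{(a)}\Pi=\Pi X_i^{(a)}$. The sum of \eqref{E:push} over two opposite colourings is a relation in $P_iP_jP_i$, so it holds, and so does its reversed form. The relations \eqref{E:slide} follow from (W1), (W2) and the rotation relations, and the circle equals $2d$.

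These are the only facts used in Proposition \ref{P:YB} and Section \ref{SS:span}, so those arguments apply with this $\Pi$. They show that $\End(\one)$ is spanned by the identity, and that $\Hom(\one,S^{\otimes2r})$ is spanned by webs which map to the distinct basis elements \eqref{E:orbits}. Hence the functor is fully faithful on tensor powers of $S$. Every object is a retract of such a power, which completes the proof.
\end{proof}

\begin{thebibliography}{BER26}

\bibitem[AST18]{AST} H.~H.~Andersen, C.~Stroppel and D.~Tubbenhauer, \emph{Cellular structures using $U_q$-tilting modules}, Pacific J. Math. 292 (2018).

\bibitem[BaW18]{BaW} H.~Bao and W.~Wang, \emph{A new approach to Kazhdan--Lusztig theory of type $B$ via quantum symmetric pairs}, Ast\'erisque 402 (2018).

\bibitem[BeW18]{BeW} C.~Berman and W.~Wang, \emph{Formulae of $\imath$-divided powers in $U_q(\mathfrak{sl}_2)$}, J. Pure Appl. Algebra 222 (2018).

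\bibitem[BER24]{BER1} E.~Bodish, B.~Elias and D.~E.~V.~Rose, \emph{Spin link homology}, arXiv:2407.00189.

\bibitem[BER26]{BER2} E.~Bodish, B.~Elias and D.~E.~V.~Rose, \emph{Type $B$ webs}, arXiv:2607.13252.

\bibitem[BERT]{BERT} E.~Bodish, B.~Elias, D.~E.~V.~Rose and L.~Tatham, \emph{Type $C$ webs}, arXiv:2103.14997.

\bibitem[BT24]{BT} E.~Bodish and D.~Tubbenhauer, \emph{Orthogonal webs and semisimplification}, arXiv:2401.00704.

\bibitem[BW23]{BW} E.~Bodish and H.~Wu, \emph{Webs for the quantum orthogonal group}, arXiv preprint, September 2023.

\bibitem[CKM14]{CKM} S.~Cautis, J.~Kamnitzer and S.~Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. 360 (2014).

\bibitem[CLW21]{CLW} X.~Chen, M.~Lu and W.~Wang, \emph{Serre--Lusztig relations for $\imath$quantum groups}, Comm. Math. Phys. 382 (2021).

\bibitem[Eli15]{Eli} B.~Elias, \emph{Light ladders and clasp conjectures}, arXiv:1510.06840.

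\bibitem[Jan96]{Jan} J.~C.~Jantzen, \emph{Lectures on quantum groups}, Graduate Studies in Mathematics 6, Amer. Math. Soc., 1996.

\bibitem[Kan98]{Kan} M.~Kaneda, \emph{Based modules and good filtrations in algebraic groups}, Hiroshima Math. J. 28 (1998).

\bibitem[Kup96]{Kup} G.~Kuperberg, \emph{Spiders for rank $2$ Lie algebras}, Comm. Math. Phys. 180 (1996).

\bibitem[MS25]{MS} P.~J.~McNamara and A.~Savage, \emph{The quantum spin Brauer category}, arXiv:2504.16618.

\bibitem[Wen11]{Wen1} H.~Wenzl, \emph{On centralizer algebras for spin representations}, arXiv:1107.4183.

\bibitem[Wen20]{Wen2} H.~Wenzl, \emph{Dualities for spin representations}, arXiv:2005.11299.

\bibitem[Wes06]{Wes} B.~W.~Westbury, \emph{Invariant tensors for the spin representation of $\mathfrak{so}(7)$}, arXiv:math/0601209.

\end{thebibliography}

\end{document}
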